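\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dm}{dm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf The minimax rate of modal clustering over Morse densities, and a bandwidth selector that attains it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Modal clustering identifies groups with the domains of attraction of the modes of a density. This population partition is well defined for every Morse density, but in more than one dimension its estimation error has been bounded only under further geometric assumptions. We determine, up to a logarithmic factor, the minimax expected distance in measure over Morse densities in every dimension $d\geq2$, with no assumption on the cluster boundaries. The rate is $n^{-\vartheta/F_m}$. Here $\vartheta$ is an explicit smoothing exponent, $m$ counts the saddle points and minima, and $F_m$ is a generalized Fibonacci number determined by the dimension and by the conditioning of those points. Apart from one exceptional planar case, the exponent therefore decays geometrically with the number of clusters. The rate is attained by a fully data-driven procedure that selects the bandwidth anew at each step of the gradient ascent. The proof also gives the sharp H\"older exponent with which a modal partition depends on the density gradient.
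\end{abstract}

\section{Introduction}

A clustering method can be assessed statistically once there is a population partition for it to estimate. In \textit{modal clustering}, which goes back to \cite{FH75}, this partition consists of the domains of attraction of the density modes. Chac\'on \cite{Ch15} made the definition precise for Morse densities. As a loss function he proposed the \textit{distance in measure}, which is the probability mass that receives the wrong label.

Two basic questions follow: how small can the expected loss be made, and how should the data be smoothed to achieve it? Casa, Chac\'on and Menardi \cite{CCM20} found the asymptotic expected loss of the kernel estimator on the line, and derived bandwidth selectors from it. There the cluster boundaries are finitely many local minima. In higher dimensions the boundaries depend on the whole gradient flow, and \cite{CCM20} studied this case by simulation only.

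Under the Morse assumption, hill-climbing methods are known to be consistent \cite{AMP16,AQ22}. The available bounds on the clustering error require more. In \cite{ACSW15}, polynomial rates are obtained under a low noise condition, which makes the density on the cluster boundaries tend to zero. In fixed dimension, and under a different condition, the same paper shows that errors occur only within a logarithmically shrinking distance of the boundaries. The work closest to ours is \cite{CGW17}. It bounds the displacement of the boundaries by a multiple of the uniform error in the gradient, for Morse--Smale densities whose flow moves away from the boundaries. We are not aware of an earlier polynomial rate for general Morse densities, or of a minimax lower bound for them.

We answer both questions, up to a logarithmic factor, for Morse densities of smoothness $s\geq3$ in dimension $d\geq2$. The minimax rate is $n^{-\vartheta/F_m}$, where
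\begin{equation}\label{eq:theta}
\vartheta=\min\Big\{\frac{s-1}{2s+d-1},\ \frac{s-1+1/\kappa}{2s+d}\Big\}
\end{equation}
and
\begin{equation}\label{eq:fib}
F_1=1,\qquad F_j=\kappa\,(F_{j-1}+\dots+F_{j-d+1})\quad(j\geq2),
\end{equation}
with $F_j=0$ for $j\leq0$. In these formulas $m$ bounds the number of non-modal critical points, counted with their indices, and $\kappa$ bounds the condition numbers of their Hessians. The factor $F_m$ has no counterpart on the line. It arises because a succession of saddle points can press a substantial mass against a cluster boundary. The main work is to show that no Morse density can do this more efficiently than (\ref{eq:fib}) allows.

Section \ref{sec:back} fixes the setting. Section \ref{sec:main} presents the minimax theorem, the stability result behind it and the bandwidth selector, and Section \ref{sec:concl} concludes. The upper bounds are proved in Appendix \ref{app:proofs} and the lower bounds in Appendix \ref{app:lower}.

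\section{Background}\label{sec:back}

Let $f$ be a density on $\R^d$, $d\geq2$, and let $\varphi_t$ be its gradient flow, so that $\partial_t\varphi_t(x)=\nabla f(\varphi_t(x))$ and $\varphi_0(x)=x$. The \textit{index} $u(p)$ of a nondegenerate critical point $p$ will mean the number of positive eigenvalues of $\nabla^2f(p)$. Modes have index $0$, a mountain pass has index $1$, and local minima have index $d$.

To keep the problem separate from that of estimating the tails, we cluster a fixed closed ball $\Omega$ into which the gradient points. After rescaling, $\Omega$ is the unit ball. Given $s\geq3$, $L,\eta>0$, $\kappa\geq1$ and an integer $m\geq1$, let $\mathcal F$ be the class of densities on $\R^d$ with the following properties.
\begin{enumerate}
\item[(F1)] The derivatives of orders $0,\dots,\lceil s\rceil-1$ are bounded by $L$ in operator norm, and the last one is H\"older continuous with exponent $s-\lceil s\rceil+1$ and constant $L$.
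\item[(F2)] $\langle\nabla f(x),x\rangle\leq-\eta$ on $\partial\Omega$, and $|\nabla f(x)|+\sigma_{\min}(\nabla^2f(x))\geq\eta$ on $\Omega$, where $\sigma_{\min}$ is the smallest singular value.
\item[(F3)] The indices of the critical points in $\Omega$ add up to at most $m$. At each of these points that is not a mode, the ratio of the largest to the smallest absolute eigenvalue of the Hessian is at most $\kappa$.
\end{enumerate}
Apart from smoothness and the inward gradient, these conditions only attach numbers to the Morse property. A Morse density with $r$ modes whose other critical points are all passes has total index $r-1$.

The population clustering $\mathscr C_f$ consists of the sets $\{x\in\Omega:\varphi_t(x)\to p\}$, one for each mode $p\in\Omega$. They cover $\Omega$ up to a null set. Given two finite partitions of $\Omega$, padded with empty sets to a common length, their distance in measure is
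\[
\dm_f(\mathscr C,\mathscr D)=\frac12\min_\pi\sum_i\int_{C_i\triangle D_{\pi(i)}}f ,
\]
where $\pi$ ranges over permutations. For a partition $\hat{\mathscr C}$ computed from an i.i.d.\ sample $X_1,\dots,X_n$, the risk is the expected distance in measure of \cite{CCM20}. The minimax risk is
\[
\mathcal R_n=\inf_{\hat{\mathscr C}}\ \sup_{f\in\mathcal F}\ \mathbb E_f\,\dm_f(\hat{\mathscr C},\mathscr C_f).
\]

Our procedure uses the kernel estimators
\[
\hat f_h(x)=\frac1{nh^d}\sum_{i=1}^nK\Big(\frac{x-X_i}h\Big).
\]
The kernel $K$ is smooth, is supported in the unit ball, integrates to one and has vanishing moments of orders $1,\dots,q$. We assume $s\leq q+2$, so that an ordinary symmetric kernel covers the case $s=3$.

Throughout, $c$ and $C$ are positive constants that depend only on $d$, $s$, $L$, $\eta$, $\kappa$, $m$ and $K$. The Lebesgue measure of a set $A$ is written $|A|$.

\section{Optimal rates for modal clustering}\label{sec:main}

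\subsection{The minimax rate}

\begin{theorem}\label{thm:minimax}
Let $d\geq2$, $s\geq3$, $L>0$, $\kappa\geq1$ and $m\geq2$. There is $\eta_0>0$ such that, for $0<\eta\leq\eta_0$ and all large $n$,
\[
c\,n^{-\vartheta/F_m}\ \leq\ \mathcal R_n\ \leq\ C\,n^{-\vartheta/F_m}(\log n)^{m+2},
\]
with $\vartheta$ and $F_m$ given by (\ref{eq:theta}) and (\ref{eq:fib}).
\end{theorem}

The following informal picture explains the recursion. Consider a saddle with eigenvalues $1,-\kappa,\dots,-\kappa$. Trajectories that arrive within $e^{-t}$ of its stable manifold stay near it for a time $t$. They leave squeezed by $e^{-\kappa t}$ in all $d-1$ transversal directions. If they then meet another saddle, one of these directions is expanded and the others are squeezed again. A direction can be squeezed by $d-1$ successive saddles before it is expanded, so the successive waiting times satisfy (\ref{eq:fib}). A set of mass $\beta$ thus arrives within $\beta^{F_m}$ of the last boundary, whose position can be estimated only to within $n^{-\vartheta}$.

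Calculations of this kind are familiar in the theory of heteroclinic cycles \cite{KM95,PA11}. A chain of saddles with geometrically growing waiting times was also used in \cite{Du17} to slow down gradient descent. For the upper bound we need the converse, which must hold for saddles of any index, connected in any way.

\subsection{Stability of the modal partition}

The converse is deterministic. It bounds the volume of the points whose destination can be changed by small errors along the way. This is related to the final state sensitivity of \cite{GMOY83}, where only the initial point is perturbed. We allow larger errors where the flow is slow. Given $\eps>0$, $0\leq\gamma\leq1/2$ and $0<\omega\leq1$, a \textit{pseudo-orbit} is a sequence $y_0,y_1,\dots$ in $\Omega$ such that
\begin{equation}\label{eq:pseudo}
|y_{k+1}-\varphi_1(y_k)|\leq\eps\,\max\{|\nabla f(y_k)|,\omega\}^{-\gamma}.
\end{equation}
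Put $\eps_*=\eps\max\{1,\omega^{1/\kappa-\gamma}\}$ and $\rho=\eta/(20L)$.

\begin{proposition}\label{prop:pseudo}
Let $f\in\mathcal F$ and $\eps\omega^{-\gamma}\leq c$. There is a set $A\subset\Omega$ with
\[
|A|\leq C\,\eps_*^{1/F_m}\log^{m+1}(1/\eps_*)
\]
such that, for every $x\in\Omega\setminus A$, the trajectory $\varphi_t(x)$ converges to a mode $p$ and every pseudo-orbit starting at $x$ satisfies $|y_k-p|\leq\rho$ for all $k\geq C\log(1/\eps_*)$.
\end{proposition}

The case $\gamma=0$ applies to any plug-in estimator.

\begin{theorem}\label{thm:holder}
Let $f\in\mathcal F$. Let $g$ be a $C^2$ function with $|\nabla g-\nabla f|\leq\eps\leq c$ and $\|\nabla^2g-\nabla^2f\|\leq\eta/4$ on $\Omega$. Then
\[
\dm_f(\mathscr C_g,\mathscr C_f)\leq C\,\eps^{1/F_m}\log^{m+1}(1/\eps).
\]
The exponent is sharp: under the conditions of Theorem \ref{thm:minimax} there are $C^\infty$ functions $f_0$ and $e$ such that, for all small $\eps\geq0$, $f_0-\eps e\in\mathcal F$ and $\dm_{f_0}(\mathscr C_{f_0-\eps e},\mathscr C_{f_0})\geq c\,\eps^{1/F_m}$.
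\end{theorem}

\subsection{Bandwidth selection along the gradient ascent}

Following an integral curve averages the noise in an estimated vector field, which saves one power of $h$ in the variance. This was shown in \cite{KSC07} for regression, and in \cite{AQ26} for a gradient line of a density over a bounded time interval. The saving disappears near critical points, where the curve hardly moves. We therefore choose the bandwidth separately for each unit of time, using Lepski's comparison principle \cite{LMS97}.

Let $h_0=n^{-1/(d+5)}$ and $\mathcal H=\{h_0,2h_0,4h_0,\dots\}\cap(0,1]$. Let $\Phi_h$ be the time-one map of the gradient flow of $\hat f_h$. Define
\[
\sigma(h,y)=\frac{\log n}{\big(nh^{d+1}\max\{h,|\nabla\hat f_{h_0}(y)|\}\big)^{1/2}},
\]
and let $\hat h(y)$ be the largest $h\in\mathcal H$ such that
\[
|\Phi_h(y)-\Phi_{h'}(y)|\leq2\sigma(h',y)\qquad\text{for all }h'\in\mathcal H\text{ with }h'\leq h .
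\]
The partition $\hat{\mathscr C}_n$ labels a point $x\in\Omega$ as follows.
\begin{enumerate}
\item Starting from $y_0=x$, iterate $y_{k+1}=\Phi_{\hat h(y_k)}(y_k)$ for $\lceil\log^2n\rceil$ steps.
\item Assign $x$ to the local maximum of $\hat f_{h_0}$ in $\Omega$ that is nearest to the last iterate.
\end{enumerate}
Ties are broken by any fixed rule. If $\hat f_{h_0}$ has no local maximum in $\Omega$, or infinitely many, a single cluster is returned.

\begin{theorem}\label{thm:adaptive}
For all $3\leq s\leq q+2$, $L,\eta>0$, $\kappa\geq1$ and $m\geq1$, and all large $n$,
\[
\sup_{f\in\mathcal F}\mathbb E_f\,\dm_f(\hat{\mathscr C}_n,\mathscr C_f)\leq C\,n^{-\vartheta/F_m}(\log n)^{m+2}.
\]
\end{theorem}

The procedure uses none of $s,L,\eta,\kappa,m$, so it attains the rate of Theorem \ref{thm:minimax} over all these classes simultaneously.

\subsection{Some remarks}

\begin{remark}
In the plane $F_m=\kappa^{m-1}$. For $2\leq m\leq d$ we have $F_m=\kappa(1+\kappa)^{m-2}$. For $d=3$ and $\kappa=1$ the $F_m$ are the Fibonacci numbers. In every case other than $d=2$, $\kappa=1$, they grow geometrically. The densities in the lower bound have exactly $m+1$ modes. For example, with $d=s=3$, perfectly conditioned saddles and seven clusters, the rate is $n^{-1/32}$.
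\end{remark}

\begin{remark}
Smoothness does not remove the factor $F_m$. The proof in Appendix \ref{app:lower} gives the lower bound $c\,n^{-1/(2F_m)}$ even for the known one-parameter family $f_0-\eps e$ of Theorem \ref{thm:holder}.
\end{remark}

\begin{remark}
The rate is a worst-case one, and individual densities can be easier, as in \cite{CGW17}. However, Theorem \ref{thm:holder} shows that for fixed $n$ the risk of any procedure is continuous in $f$ for the norm $\|\cdot\|_{C^2(\Omega)}+\|\cdot\|_{L^1(\R^d)}$. Hence no qualitative assumption that holds on a dense subset of $\mathcal F$ can improve the minimax rate.
\end{remark}

\begin{remark}
Consider ordinary kernel modal clustering with a bandwidth suited to gradient estimation, $h=(\log n/n)^{1/(2s+d)}$. By Theorem \ref{thm:holder} and (\ref{eq:sup}) below, its risk is at most $n^{-(s-1)/\{(2s+d)F_m\}}$ up to logarithms. This exponent is at least $1-1/(2s+d)\geq7/8$ times the optimal one. This is in line with the good performance of gradient bandwidths reported in \cite{CCM20}.
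\end{remark}

\section{Conclusions}\label{sec:concl}

The difficulty of multivariate modal clustering has two sources. The statistical one, measured by $\vartheta$, is the accuracy with which a trajectory can be located relative to a nearby boundary. It can be optimized by selecting the bandwidth along the ascent. The geometric one, measured by $F_m$, is the mass that the flow can bring that close to a boundary, and no estimator can avoid it.

We have not determined whether some power of $\log n$ is necessary. Densities with smoothness below three, and the error made outside a fixed ball, are also beyond the scope of these results.

\appendix

\section{Proofs}\label{app:proofs}

\subsection{Passages near critical points}

By (F1), $\nabla f$ and $\nabla^2f$ are $L$-Lipschitz. The map $\varphi_t$ is $e^{L|t|}$-Lipschitz, and
\begin{equation}\label{eq:transport}
D\varphi_t(x)\nabla f(x)=\nabla f(\varphi_t(x)).
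\end{equation}
By (F2), $\Omega$ is forward invariant and $\varphi_1(\Omega)$ is at distance at least $c$ from $\partial\Omega$. Also, the critical points in $\Omega$ are at distance at least $\eta/L=20\rho$ from $\partial\Omega$ and from one another. For a critical point $p$, let $B_p$ be the closed ball $B(p,\rho)$ and let $H_p=\nabla^2f(p)$. On $B_p$ we have $\|\nabla^2f-H_p\|\leq\eta/2$ and $|\nabla f(x)|\geq\eta|x-p|/2$.

For each $\rho'>0$, $|\nabla f|$ is bounded below, uniformly over $\mathcal F$, at the points of $\Omega$ that are at least $\rho'$ away from the critical points. Otherwise the Arzel\`a--Ascoli theorem gives $f_k\to f_\infty$ in $C^2(\Omega)$ and such points $x_k\to x$, with $\nabla f_\infty(x)=0$. By (F2), $x$ is interior and nondegenerate. Then $f_k$ has a critical point tending to $x$, a contradiction.

Let $p$ be a non-modal critical point, of index $u$, and let $\lambda_1\geq\dots\geq\lambda_d$ be the eigenvalues of $H_p$. Put $\mu=\max\{0,-\lambda_d\}$. With a duration $\tau\geq0$ we associate
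\[
U=\tau(\lambda_1+\dots+\lambda_u),\qquad V=\tau\mu,\qquad G=\tau\max\{0,\lambda_1+\lambda_2\}.
\]
These measure the total expansion, the strongest contraction and the growth of transversal errors, respectively. Note that $\eta\tau\leq\lambda_1\tau\leq U$ and $G\leq U$.

Let $S(p,\tau)$ be the set of $x$ such that $\varphi_t(x)\in B_p$ for $0\leq t\leq\tau$. Part (b) of the next lemma is a localized form of the volume lemma of \cite{BR75}.

\begin{lemma}\label{lem:local}
(a) For $x\in S(p,\tau)$, the matrix $J=D\varphi_\tau(x)$ satisfies
\[
\|J\|\leq Ce^{\lambda_1\tau},\quad\|J^{-1}\|\leq Ce^V,\quad\|{\textstyle\bigwedge^2}J\|\leq Ce^G,\quad c\leq e^{-\tau\tr H_p}\det J\leq C.
\]
(b) Every ball of radius $R$ meets $S(p,\tau)$ in a set of volume at most $CR^{d-u}e^{-U}$.
\end{lemma}

\begin{proof}
Split vectors as $w=w_++w_-$ along the positive and negative spectral subspaces $E_\pm$ of $H_p$, and put $Q(w)=|w_+|^2-|w_-|^2$. The difference $w(t)$ of two trajectories in $B_p$ solves $w'=(H_p+M(t))w$ with $\|M\|\leq\eta/2$. So does a solution of the variational equation. In both cases
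\begin{equation}\label{eq:cone}
Q(w)'=2\langle w_+-w_-,(H_p+M)w\rangle\geq\eta|w|^2 .
\end{equation}

(a) Take $w=\varphi_t(x)-p$ with $x\neq p$. Since $|Q|\leq|w|^2$, the function $\operatorname{sign}(Q)|Q|^{1/2}$ increases at rate at least $\eta|w|/2$. Thus $\int_0^\tau|w|\,dt\leq4\rho/\eta$, and
\begin{equation}\label{eq:integrable}
\int_0^\tau\|\nabla^2f(\varphi_t(x))-H_p\|\,dt\leq C .
\end{equation}
Under the variational equation, lengths grow at a rate between the extreme eigenvalues of $\nabla^2f$. Areas grow at a rate at most the sum of the two largest eigenvalues, and volumes at a rate equal to the trace. Together with (\ref{eq:integrable}), this gives (a).

(b) Consider the intersection of $S(p,\tau)$ with an affine subspace parallel to $E_+$. By (\ref{eq:cone}), the map $x\mapsto(\varphi_\tau(x)-p)_+$ is injective on it. Its image lies in a ball of radius $\rho$.

Let $W(t)$ be the restriction of $D\varphi_t(x)$ to $E_+$. By (\ref{eq:cone}), $W_+$ is invertible and $\|W_-W_+^{-1}\|\leq1$. Hence
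\[
(\log\det W_+)'\geq\lambda_1+\dots+\lambda_u-2d\,\|\nabla^2f(\varphi_t(x))-H_p\| .
\]
By (\ref{eq:integrable}), the map has Jacobian at least $ce^U$. So the intersection has $u$-dimensional measure at most $Ce^{-U}$, and Fubini's theorem gives (b).
\end{proof}

Fix $\rho'>0$, depending only on the class, so small that for every critical point $p$ and all $a\leq b$,
\begin{equation}\label{eq:noreturn}
\varphi_a(x),\varphi_b(x)\in B(p,\rho')\ \Longrightarrow\ \varphi_t(x)\in B(p,\rho/2)\ \text{ for }a-1\leq t\leq b+1.
\end{equation}
This is possible because $f$ varies by at most $L\rho'^2$ on $B(p,\rho')$, whereas it increases by at least $c$ along a trajectory that goes from $B(p,\rho/4)$ to $\partial B(p,\rho/2)$. The extra unit of time at each end only requires $e^L\rho'\leq\rho/2$. We call $B(p,\rho')$ the \textit{inner ball} of $p$.

Given $x\in\Omega$, follow $\varphi_k(x)$, $k=0,1,\dots$, until it enters the inner ball of a mode, if it ever does. Let $p_1,p_2,\dots$ be the non-modal critical points whose inner balls it visits. Let $a_i\leq b_i\leq\infty$ be the first and last times of visit to the inner ball of $p_i$. By (\ref{eq:noreturn}) the \textit{passages} $[a_i,b_i]$ are disjoint, and we list them in order.

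Outside the inner balls the speed $|\nabla f|$ is at least $c$, and one step raises $f$ by at least $c$. So the number of steps outside the passages is at most a constant $N_0$. The speed is also at least $c$ at the times $b_i<\infty$ and $a_i>0$, because the trajectory is outside all inner balls at times $b_i+1$ and $a_i-1$.

We write $u_i,U_i,V_i,G_i$ for the quantities attached to $p_i$ and $\tau_i=b_i-a_i$, and set
\[
m_i=u_1+\dots+u_i\leq m,\qquad\nu_{ij}=\min\{d-1,\,m_j-m_i\}\quad(i<j).
\]

\subsection{The volume of an itinerary}

An \textit{itinerary} $I=(p_i,a_i,b_i)_{i\leq j}$ is a list of distinct non-modal critical points and of integers $0\leq a_1\leq b_1<a_2\leq\dots\leq b_j$, with $a_1+\sum_{i<j}(a_{i+1}-b_i)\leq N_0$. Let $A_I$ be the set of $x\in\Omega$ such that $\varphi_t(x)\in B(p_i,\rho/2)$ for all $t\in[a_i,b_i]$ and all $i\leq j$.

\begin{lemma}\label{lem:volume}
For every itinerary, $|A_I|\leq C\exp\big(-\sum_{i\leq j}U_i+\sum_{i<j}\nu_{ij}V_i\big)$.
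\end{lemma}

\begin{proof}
Let $l$ be the smallest index with $m_j-m_l\leq d-1$. We use coverings for the passages $l,\dots,j$, and only Jacobians for the earlier ones.

Put $R_l=\rho/4$ and $R_{i+1}=c_1e^{-V_i}R_i$, with $c_1$ a small constant. For $i\geq l$ let $N_i$ be the open $R_i$-neighbourhood of $\varphi_{a_i}(A_I)$, and let $S_i=S(p_i,\tau_i)$. A maximal $R_i$-separated subset of $\varphi_{a_i}(A_I)$ has at most $C|N_i|R_i^{-d}$ points, and the balls of radius $2R_i$ around them cover $N_i$. Lemma \ref{lem:local}(b) gives
\begin{equation}\label{eq:cover}
|N_i\cap S_i|\leq Ce^{-U_i}R_i^{-u_i}|N_i| .
\end{equation}

Next, join a point of $N_{i+1}$ to $\varphi_{a_{i+1}}(A_I)$ by a segment shorter than $R_{i+1}$, and flow the segment backwards. At time $b_i$ its length is at most $e^{LN_0}R_{i+1}$. For as long as it then stays in $B_{p_i}$, down to time $a_i$, Lemma \ref{lem:local}(a) bounds its length by $Ce^{V_i}R_{i+1}$. For small $c_1$ this is less than $R_i\leq\rho/4$. One endpoint stays in $B(p_i,\rho/2)$, so the curve does stay in $B_{p_i}$. Hence
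\[
N_{i+1}\subset\varphi_{a_{i+1}-a_i}(N_i\cap S_i).
\]
Writing $D_i=\exp(\tau_i\tr H_{p_i})$, we obtain $|N_{i+1}|\leq CD_i|N_i\cap S_i|$.

Finally, $\varphi_{a_j}$ maps $A_I$ into $N_j\cap S_j$ with Jacobian at least $c\prod_{i<j}D_i$. Combining these bounds with (\ref{eq:cover}) and $|N_l|\leq C$ gives
\[
|A_I|\leq C\prod_{i<l}D_i^{-1}\prod_{i=l}^je^{-U_i}R_i^{-u_i}.
\]
For $i<l$ we have $\nu_{ij}=d-1$ and $D_i^{-1}\leq\exp\{-U_i+(d-1)V_i\}$. For $l\leq i<j$ we have $\nu_{ij}=m_j-m_i$, and
\[
\prod_{i=l}^jR_i^{-u_i}\leq C\exp\Big\{\sum_{l\leq i<j}(m_j-m_i)V_i\Big\}.\qedhere
\]
\end{proof}

The next lemma solves the resulting extremal problem.

\begin{lemma}\label{lem:fib}
Suppose that an itinerary and a number $\Theta\geq0$ satisfy
\[
\sum_{i\leq l}U_i\leq\Theta+\sum_{i<l}\nu_{il}V_i\qquad(l=1,\dots,j).
\]
Then $U_l+\sum_{i<l}G_i\leq F_{m_l}\Theta\leq F_m\Theta$ for $l=1,\dots,j$.
\end{lemma}

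\begin{proof}
By (\ref{eq:fib}), $F_{k-1}\leq F_k\leq(1+\kappa)F_{k-1}$ for $k\geq2$. For $k\geq1$ put $w_k=\kappa\min\{d-1,k\}-1\geq0$. Summing (\ref{eq:fib}) over the first $k$ indices gives
\begin{equation}\label{eq:summed}
F_k=1+\sum_{r=1}^{k-1}w_{k-r}F_r .
\end{equation}
We use induction on $l$, so we may assume $U_i\leq F_{m_i}\Theta$ for $i<l$. The hypothesis gives
\[
U_l+\sum_{i<l}G_i\leq\Theta+\sum_{i<l}(\nu_{il}V_i+G_i-U_i).
\]
By (\ref{eq:summed}) it suffices to prove, for each $i<l$ and with $m_0=0$, that
\begin{equation}\label{eq:each}
\nu_{il}V_i+G_i-U_i\leq\Theta\sum_{m_{i-1}<r\leq m_i}w_{m_l-r}F_r .
\end{equation}
Put $k=m_l-m_i\geq1$ and $\nu=\nu_{il}$, so that $w_k=\kappa\nu-1$.

Suppose first that $u_i=1$. We claim that $V_i+G_i\leq\kappa U_i$. If $\lambda_1\leq|\lambda_2|$, this says $\mu\leq\kappa\lambda_1$, which holds by (F3). Otherwise,
\[
\mu+\lambda_1-|\lambda_2|\leq\lambda_1+(\kappa-1)|\lambda_2|\leq\kappa\lambda_1 .
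\]
So the left side of (\ref{eq:each}) is at most $w_kU_i\leq w_kF_{m_i}\Theta$.

If $u_i=d$, then $V_i=0$ and the left side is nonpositive.

In the remaining case $2\leq u_i<d$. Then $d\geq3$, so $w_{k+1}\geq1$. Also $V_i\leq\kappa U_i/2$, so the left side is at most $\frac12\kappa\nu F_{m_i}\Theta$. We have $\frac12\kappa\nu\leq w_k+(1-\kappa/2)_+$, and $(1-\kappa/2)_+(1+\kappa)\leq1$ because $\kappa\geq1$. Therefore
\[
\tfrac12\kappa\nu F_{m_i}\leq w_kF_{m_i}+w_{k+1}F_{m_i-1},
\]
which proves (\ref{eq:each}).
\end{proof}

\subsection{Propagation of errors}

An error along the flow only changes the timing of a trajectory. To obtain the sharp exponent we must discard it after each passage.

\begin{lemma}\label{lem:passage}
Let $p$ be a non-modal critical point and $\tau\geq0$ an integer. Let $z_t=\varphi_t(z_0)$ lie in $B(p,\rho/2)$ for $0\leq t\leq\tau$. Put $v_t=|\nabla f(z_t)|$ and assume $v_\tau\geq c_0>0$. Let $y_0,\dots,y_\tau$ satisfy (\ref{eq:pseudo}), with $|y_0-z_0|\leq\Delta$. If
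\[
\xi=(\Delta+\tau\eps_*v_0^{-\gamma})e^{\lambda_1\tau}\leq c,
\]
then there is $t$ with $|t|\leq C\xi$ and $|y_\tau-\varphi_t(z_\tau)|\leq C(\Delta+\tau\eps)e^G$. The constants may depend on $c_0$.
\end{lemma}

\begin{proof}
By (\ref{eq:transport}) and Lemma \ref{lem:local}(a),
\begin{equation}\label{eq:speed}
v_k\geq c\,e^{-\lambda_1(\tau-k)}\qquad\text{and}\qquad v_k\geq c\,v_0e^{-\mu k}.
\end{equation}
Define curves $\Gamma_k$ from $z_k$ to $y_k$ as follows. The curve $\Gamma_0$ is a segment, and $\Gamma_{k+1}$ is $\varphi_1(\Gamma_k)$ followed by the segment from $\varphi_1(y_k)$ to $y_{k+1}$. We claim that, for a suitable constant $C_2$,
\begin{equation}\label{eq:length}
\operatorname{length}(\Gamma_k)\leq C_2\,\xi\,e^{-\lambda_1(\tau-k)}\qquad(0\leq k\leq\tau).
\end{equation}

This is clear for $k=0$. Suppose that it holds up to some $k<\tau$. If $\xi$ is small, then for every $i\leq k$ the curves $\varphi_t(\Gamma_i)$, $0\leq t\leq1$, lie in $B_p$. By (\ref{eq:speed}), also $v_i/2\leq|\nabla f|\leq2v_i$ on $\Gamma_i$. Put $\zeta_i=\max\{e^{-\mu i},\omega\}\in[\omega,1]$. Since $\mu\leq\kappa\lambda_1$, we have $e^{-\lambda_1i}\leq\zeta_i^{1/\kappa}$. So the segment added at time $i+1$ has length at most
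\[
C\eps v_0^{-\gamma}\zeta_i^{-\gamma}\leq C\eps v_0^{-\gamma}\zeta_i^{1/\kappa-\gamma}e^{\lambda_1i}\leq C\eps_*v_0^{-\gamma}e^{\lambda_1i}.
\]
Apply Lemma \ref{lem:local}(a) once to each segment, from its creation until time $k+1$. This gives (\ref{eq:length}) for $k+1$, with a constant that does not depend on $C_2$, and the claim follows.

Now define the transversal length of a curve by $T(\Gamma)=\int|\Gamma'\wedge\nabla f(\Gamma)|$. The first segment has $T\leq L\Delta$. The segment added at time $i+1$ has $T\leq2v_{i+1}\,\eps(v_i/2)^{-\gamma}\leq C\eps$. By (\ref{eq:transport}) and the bound on $\bigwedge^2J$,
\[
T(\Gamma_\tau)\leq C(\Delta+\tau\eps)e^G .
\]

Parametrize $\Gamma=\Gamma_\tau$ by $\theta\in[0,1]$, and note that $|\nabla f|\geq c_0/2$ on it. Define $t(\theta)$ by $t(0)=0$ and $t'=\langle\Gamma',\nabla f(\Gamma)\rangle/|\nabla f(\Gamma)|^2$. Then $|t(\theta)|\leq C\xi\leq1$. The curve $\theta\mapsto\varphi_{-t(\theta)}(\Gamma(\theta))$ has velocity $D\varphi_{-t}\,(\Gamma'-t'\nabla f(\Gamma))$, whose norm is at most $C|\Gamma'\wedge\nabla f(\Gamma)|$. Hence $|\varphi_{-t(1)}(y_\tau)-z_\tau|\leq CT(\Gamma_\tau)$, and we take $t=t(1)$.
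\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pseudo}]
Put $\Lambda=\log(1/\eps_*)$, and define $E$ by $e^{-E}=C_1\eps_*\Lambda$, where $C_1$ is a large constant. Since $\eps_*\leq\eps\omega^{-\gamma}$ is small, $0<E\leq\Lambda$. Call $x$ \textit{good} if
\begin{enumerate}
\item[(i)] $U_j+\sum_{i<j}G_i\leq E$ for each of its passages $j$; and
\item[(ii)] in case $a_1=0$, its first passage satisfies $|\nabla f(x)|^{-\gamma}e^{\lambda_1\tau_1}\leq e^E$.
\end{enumerate}
Let $A$ be the set of points that are not good.

\textit{Good points are correctly labelled.} For a good $x$ every $\tau_j$ is at most $\Lambda/\eta$. So its trajectory reaches the inner ball of a mode $p$ by time $N_0+m\Lambda/\eta$. Up to that time we compare $y_k$ with $\varphi_{k+t}(x)$, where the shift $t$ starts at $0$ and is updated after each passage. We claim that, from the end of passage $j-1$ to the start of passage $j$,
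\begin{equation}\label{eq:track}
|t|\leq C/C_1,\qquad|y_k-\varphi_{k+t}(x)|\leq C\eps\Lambda\exp\Big(\sum_{i<j}G_i\Big)\leq C/C_1,
\end{equation}
with $C$ independent of $C_1$. The claim includes the stretches before the first passage and after the last one. The final inequality follows from (i), since $G_{j-1}\leq U_{j-1}$.

Outside the passages, (\ref{eq:track}) implies $|\nabla f(y_k)|\geq c$. Each of these at most $N_0$ steps therefore multiplies the error by at most $e^L$ and adds at most $C\eps$. For passage $j$ we apply Lemma \ref{lem:passage} with $z_0=\varphi_{a_j+t}(x)$, which (\ref{eq:noreturn}) permits. If $a_j>0$, then $v_0\geq c$, and (i) gives $\xi\leq C\eps_*\Lambda e^E=C/C_1$. If $a_j=0$, then $\Delta=0$, and (ii) gives the same bound. The lemma yields (\ref{eq:track}) for $j+1$. There are at most $m$ passages, so the constants remain bounded and the claim holds.

For large $C_1$ the pseudo-orbit thus enters $B_p$. It never leaves, because $|\varphi_1(y)-p|\leq e^{-\eta/2}|y-p|$ on $B_p$ and the errors are at most $\eps\omega^{-\gamma}\leq c$.

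\textit{The volume on which (i) fails.} Let $j$ be the first passage that violates (i). Shorten it to the least integer duration for which the violation persists. Then $x\in A_I$ for an itinerary $I$ whose durations are all at most $\Lambda/\eta+1$, and for which $U_j+\sum_{i<j}G_i>E$. There are at most $C\Lambda^m$ such itineraries.

If $|A_I|>0$, apply Lemma \ref{lem:volume} to each initial part of $I$. This shows that $\Theta=\log(C/|A_I|)\geq0$ satisfies the hypothesis of Lemma \ref{lem:fib}. Hence $E<F_m\Theta$, that is, $|A_I|\leq Ce^{-E/F_m}$.

\textit{The volume on which only (ii) fails.} Suppose that $p_1$ has index $u<d$ and that $e^{-k-1}<|x-p_1|\leq e^{-k}$. Failure of (ii) forces $\lambda_1\tau_1\geq E-\gamma k-C$. By Lemma \ref{lem:local}(b), these points have volume at most $Ce^{-k(d-u)}e^{-E+\gamma k}$. The sum over $k\geq0$ is at most $Ce^{-E}$.

Suppose instead that $p_1$ is a minimum, so that $m\geq d\geq2$ and $F_m\geq\kappa$. By (\ref{eq:speed}), $|\nabla f(x)|\geq ce^{-\lambda_1\tau_1}$, so failure of (ii) forces $2\lambda_1\tau_1\geq E-C$. Since $\lambda_1+\lambda_2\geq2\lambda_1/\kappa$, Lemma \ref{lem:local}(b) bounds the volume by $Ce^{-E/\kappa}$.

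Altogether, $|A|\leq C\Lambda^me^{-E/F_m}\leq C\Lambda^{m+1}\eps_*^{1/F_m}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:holder}]
The flow of $\nabla g$ preserves $\Omega$, and by Gronwall's inequality its time-one map is within $e^L\eps$ of $\varphi_1$. The critical points of $g$ in $\Omega$ lie in the balls $B_p$, where $\nabla^2g$ is nondegenerate and has the signature of $H_p$. If $p$ is a mode, then $g$ is strictly concave on $B_p$ and its gradient points into $B_p$. So $g$ has exactly one mode there, and this mode attracts all of $B_p$. By Proposition \ref{prop:pseudo} with $\gamma=0$ and $\omega=1$, the two partitions agree outside $A$. Their distance is at most $L|A|$.
\end{proof}

\subsection{The data-driven procedure}

In this subsection $\gamma=(s-1)/(2s+d-1)$ and $\omega=n^{-1/(2s+d)}\geq h_0$.

The biases of $\nabla\hat f_h$ and $\nabla^2\hat f_h$ are at most $Ch^{s-1}$ and $Ch$. The random functions below have Lipschitz constants that are polynomial in $n$. Bernstein's inequality on a grid of mesh $n^{-C}$ therefore gives uniform bounds. In particular, with probability at least $1-C/n$,
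\begin{equation}\label{eq:sup}
\sup_\Omega\|\nabla^k(\hat f_h-\mathbb E\hat f_h)\|\leq C\Big(\frac{\log n}{nh^{d+2k}}\Big)^{1/2}\qquad(k=1,2)
\end{equation}
for all $h\in\mathcal H$. The same holds for any single $h\in[h_0,1]$.

Since $nh_0^{d+5}=1$, on this event the first two derivatives of $\hat f_h$ converge to those of $f$, uniformly on $\Omega$ and over $h\in\mathcal H$ with $h\leq\omega$. Moreover $\sup_\Omega|\nabla\hat f_{h_0}-\nabla f|=o(h_0)$.

\begin{lemma}\label{lem:step}
With probability at least $1-C/n$, for all $y\in\Omega$ and all $h\in\mathcal H$ with $h\leq\omega$,
\[
|\Phi_h(y)-\varphi_1(y)|\leq Ch^{s-1}+C\Big(\frac{\log n}{nh^{d+1}\max\{h,|\nabla f(y)|\}}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
On the event (\ref{eq:sup}), for large $n$, both flows preserve $\Omega$ and $\nabla\hat f_h$ is $2L$-Lipschitz there. By Gronwall's inequality,
\[
|\Phi_h(y)-\varphi_1(y)|\leq e^{2L}\sup_{0\leq t\leq1}\Big|\int_0^t\nabla(\hat f_h-f)(\varphi_r(y))\,dr\Big| .
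\]
The bias contributes at most $Ch^{s-1}$. The rest is the centred average of
\[
Y_i=h^{-d-1}\int_0^t\nabla K\big((\varphi_r(y)-X_i)/h\big)\,dr .
\]

Put $w=\max\{h,|\nabla f(y)|\}$. On a time interval of length $1/(4L)$, the velocity of the trajectory changes by less than half its initial norm. So during $[0,1]$ the trajectory spends a time at most $Ch/w$ in any ball of radius $h$. This gives $|Y_i|\leq C/(h^dw)$. Also $\mathbb E|Y_i|\leq C/h$, and hence $\mathbb E|Y_i|^2\leq C/(h^{d+1}w)$.

Bernstein's inequality on a grid in $(t,y)$ bounds the centred average by
\[
C\Big(\frac{\log n}{nh^{d+1}w}\Big)^{1/2}+C\,\frac{\log n}{nh^dw}.
\]
The second term is negligible, because $nh^{d-1}w\geq nh_0^d\gg\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adaptive} and of the upper bound in Theorem \ref{thm:minimax}]
We work on the two events above. Their complements contribute at most $C/n$ to the risk.

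Fix $y\in\Omega$. Put $w=\max\{|\nabla f(y)|,\omega\}$ and $h^\circ=(nw)^{-1/(2s+d-1)}$. Then $ch_0\leq h^\circ\leq\omega$, and $h^\circ=\omega$ when $w=\omega$. In particular $\max\{h^\circ,|\nabla f(y)|\}=w$. Let $h_1\asymp h^\circ$ be the largest element of $\mathcal H$ not exceeding $\max\{h^\circ,h_0\}$.

The pilot gradient has error $o(h_0)$, so $\max\{h,|\nabla\hat f_{h_0}(y)|\}\asymp\max\{h,|\nabla f(y)|\}$ for $h\in\mathcal H$. It follows that
\[
\sigma(h_1,y)\asymp h_1^{s-1}\log n\asymp(nw)^{-\gamma}\log n .
\]
Since $\sigma$ decreases in $h$, Lemma \ref{lem:step} gives $|\Phi_h(y)-\varphi_1(y)|\leq\sigma(h,y)$ for all $h\in\mathcal H$ with $h\leq h_1$, once $n$ is large. Hence $\hat h(y)\geq h_1$, and
\[
|\Phi_{\hat h(y)}(y)-\varphi_1(y)|\leq3\sigma(h_1,y)\leq C\,n^{-\gamma}w^{-\gamma}\log n .
\]

This is (\ref{eq:pseudo}) with $\eps=Cn^{-\gamma}\log n$. As $(n\omega)^{-\gamma}=\omega^{s-1}$, we have $\eps\omega^{-\gamma}\to0$, so the iterates stay in $\Omega$. The same identity gives
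\[
\eps_*=C\max\{n^{-\gamma},\omega^{s-1+1/\kappa}\}\log n=C\,n^{-\vartheta}\log n .
\]
By Proposition \ref{prop:pseudo}, for $x\notin A$ the last iterate lies in $B_p$, where $p$ is the true destination of $x$. As in the proof of Theorem \ref{thm:holder}, $\hat f_{h_0}$ has exactly one local maximum in the ball $B_p$ of each mode, and no other in $\Omega$. The modes are at least $20\rho$ apart, so $x$ is labelled correctly. The loss is therefore at most $L|A|\leq Cn^{-\vartheta/F_m}(\log n)^{m+2}$.
\end{proof}

\section{Least favourable densities}\label{app:lower}

Here $m\geq2$, and $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{A chain of saddles}

\begin{lemma}\label{lem:chain}
There is a $C^\infty$ density $f_0$, positive on $\Omega$, that satisfies (F1) with $L/2$ and (F2) with some constant $2\eta_0>0$. Its critical points in $\Omega$ are $m+1$ modes and $m$ saddles $p_1,\dots,p_m$, with the following properties for some $\delta\in(0,1)$.
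\begin{enumerate}
\item[(a)] There are orthonormal coordinates $x_0,\dots,x_{d-1}$ centred at $p_j$ in which, on the cube $[-\delta,\delta]^d$,
\[
f_0=f_0(p_j)+\tfrac12\lambda^{(j)}\Big(x_1^2-\kappa\sum_{i\neq1}x_i^2\Big),\qquad\lambda^{(j)}>0 .
\]
\item[(b)] Let $j<m$. Suppose that a trajectory leaves the $j$th cube through the face $x_1=\delta$, with $y=(x_2,\dots,x_{d-1},x_0)$ small. Then it enters the next cube through the face $x_0=\delta$, at a point with $x_i=\theta_iy_i$ for $1\leq i\leq d-1$, where $c\leq\theta_i\leq C$.
\item[(c)] The two trajectories that leave $p_m$ converge to different modes.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{A building block.} Take a smooth nonincreasing function $b$ on $[0,\infty)$, constant near $0$ and zero on $[1,\infty)$. Choose it so that $b'=-1$ at exactly two points $r_1<r_2$, with $b''(r_1)<0$ and $b''(r_2)=1/(\kappa r_2)$. The function $P(w)=w_1+b(|w|)$ has exactly two critical points, $r_1e_1$ and $r_2e_1$. Their Hessians are $\operatorname{diag}(b''(r_i),-1/r_i,\dots,-1/r_i)$. The first is a mode. The second is a lower saddle, with eigenvalues proportional to $1,-\kappa,\dots,-\kappa$.

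Using a radial cutoff of small radius, replace $P$ near the saddle by its quadratic Taylor polynomial. The change is small in $C^2$, so it creates no critical points. It also preserves the symmetry about the $e_1$-axis.

The two trajectories leaving the saddle run along that axis, one to the mode and the other to infinity. Consider also a trajectory that arrives at the saddle parallel to $e_2$. It lies in the $(e_1,e_2)$-plane. Followed backwards it must leave the unit ball, since there is no lower critical point, and from then on it is a half-line parallel to $e_1$. Call it the incoming curve.

\textit{Inserting a block.} Let $g$ be smooth, with $\nabla g(z)\neq0$. Using a radial cutoff of small radius, replace $g$ near $z$ by its affine approximation. This change is small in $C^1$ and creates no critical points. Then add
\[
\varsigma|\nabla g(z)|\,(P-w_1)\big((x-z')/\varsigma\big),
\]
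in an orthonormal frame with $e_1=\nabla g(z)/|\nabla g(z)|$. Here $|z'-z|=O(\varsigma)$, and $\varsigma$ is much smaller than the radius of the ball on which $g$ is affine. This adds exactly one mode and one saddle. One trajectory from the saddle ends at the new mode. The other rises above the level of that mode before leaving the ball.

\textit{The chain.} Start from $g=-|x|^2$ and insert a block at a noncritical interior point of $\Omega$. This produces $p_1$. Given $p_j$, take $z$ on its positive $x_1$-axis, in the region where $g$ is quadratic. Insert a block there, with $e_2,\dots,e_d$ pointing along the axes of $x_2,\dots,x_{d-1},x_0$. Choose $z'$ so that the straight part of the incoming curve lies on the $x_1$-axis. We obtain a saddle $p_{j+1}$, and a smooth planar arc from $p_j$ to $p_{j+1}$ on whose interior $g$ has positive derivative.

Near this arc use coordinates $(\sigma,y)$. Here $\sigma$ is arc length, $y_1$ is the signed distance along the normal in the plane of the arc, and $y_2,\dots,y_{d-1}$ are the coordinates along $e_3,\dots,e_d$. We orient the normal so that $y=(x_2,\dots,x_{d-1},x_0)$ near $p_j$. Near $p_{j+1}$ the normal is $\pm e_1$, the expanding direction. So we may define the coordinates at $p_{j+1}$ by $x_i=y_i$ for $i\geq1$, with $x_0$ the remaining arc length.

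Near both ends of the arc, $g$ has the form
\[
\tilde g(\sigma,y)=g(\sigma,0)+\tfrac12\sum_iq_i(\sigma)y_i^2 .
\]
Extend the $q_i$ smoothly along the arc, and replace $g$ by $g+\chi(|y|/\varsigma')(\tilde g-g)$. Nothing changes near the ends. On the middle part, $\partial_\sigma(\tilde g-g)=O(|y|)$ and the cutoff does not depend on $\sigma$. So for small $\varsigma'$ the $\sigma$-derivative stays positive, and no critical point appears.

In these coordinates the Euclidean metric is $(1-k(\sigma)y_1)^2d\sigma^2+|dy|^2$, where $k$ is the curvature of the arc. Near the arc the gradient flow therefore satisfies $\dot y_i=q_i(\sigma)y_i$, with $\dot\sigma$ bounded below away from the ends. This proves (b).

The values $g(p_j)$ increase with $j$. Later modifications are made at levels above $g(p_{j+1})$, so they leave a neighbourhood of the earlier arcs untouched. The cube size $\delta$ is chosen at the end. Since $p_m$ is the highest saddle, both trajectories leaving it end at modes, and these are different by the insertion step. This proves (c).

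Finally, add a constant to make $g$ positive near $\Omega$, cut it off outside a neighbourhood of $\Omega$, and multiply by a small constant. Place the missing mass in a wide, flat, smooth bump supported outside $\Omega$. The result satisfies (F1) with $L/2$. It satisfies (F2) with some constant $2\eta_0$, by compactness.
\end{proof}

For small $\beta>0$, consider the subset of the first cube
\[
S_\beta=\{0<x_1<\beta,\ \ 0<x_i<\delta\text{ for }i\neq1\},\qquad|S_\beta|=\delta^{d-1}\beta .
\]
Within a cube, a point with $x_1>0$ flows to the face $x_1=\delta$, and its other coordinates are multiplied by $(x_1/\delta)^\kappa$. By (b) and induction on $j\geq2$, the trajectories from $S_\beta$ enter the $j$th cube with $x_0=\delta$ and
\[
0<x_i\leq C\beta^{\kappa(F_{j-1}+\dots+F_{j-d+i})}\qquad(1\leq i\leq d-1).
\]
We have $\kappa F_{m-1}\geq F_m/2$. So at the entrance of the last cube,
\begin{equation}\label{eq:bundle}
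0<x_1\leq C\beta^{F_m},\qquad0<x_i\leq C\beta^{F_m/2}\quad(2\leq i\leq d-1).
\end{equation}

\subsection{Diverting the trajectories}

In the last cube write $y=(x_1,\dots,x_{d-1})$ and $\lambda=\lambda^{(m)}$. Fix a smooth, nonnegative, nonzero function $\psi$ supported in $(1,2)$. For $0<h\leq\ell\leq\delta/4$ and $\alpha>0$, put
\[
f_1=f_0-\alpha\,\psi(x_0/\ell)\,x_1\,\chi(|y|/h).
\]
Let $\dm_{\rm Leb}$ be the distance in measure computed with Lebesgue measure on $\Omega$.

\begin{lemma}\label{lem:divert}
If $\eta\leq\eta_0$ and $\alpha\leq ch^{s-1}$, then $f_0,f_1\in\mathcal F$, both densities are at least $c$ on $\Omega$, and
\[
\int_\Omega\frac{(f_1-f_0)^2}{f_0}\leq C\alpha^2h^{d+1}\ell,\qquad\dm_{\rm Leb}(\mathscr C_{f_0},\mathscr C_{f_1})\geq c\,(\alpha\ell^{1/\kappa})^{1/F_m}.
\]
\end{lemma}

\begin{proof}
The perturbation is odd in $x_1$, so it integrates to zero. Its norm in the sense of (F1) is at most $C\alpha h^{1-s}$, which is small. Hence $f_1$ is a density satisfying (F1) and (F2), with the same number of critical points in $\Omega$ as $f_0$. The perturbation vanishes near the critical points of $f_0$. So these points and their Hessians are unchanged, and (F3) holds. The integral bound follows because the perturbation is $O(\alpha h)$ on a set of volume $O(h^{d-1}\ell)$.

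Define $\beta$ by $\beta^{F_m}=c_2\alpha\ell^{1/\kappa}$, with $c_2$ small, and follow a trajectory from $S_\beta$. On the support of the perturbation,
\[
-\kappa\lambda\delta^2/4\leq f_0-f_0(p_m)\leq\lambda\delta^2/8 .
\]
The trajectory stays below these levels until it enters the last cube, so (\ref{eq:bundle}) holds under both densities. When it reaches $x_0=2\ell$, the coordinate $x_1$ has been multiplied by $(\delta/2\ell)^{1/\kappa}$, and the others have decreased. Since $s\geq3$, we have $\alpha\leq ch^2$. So at that moment
\[
0<x_1\leq Cc_2\alpha,\qquad|(x_2,\dots,x_{d-1})|\leq C\alpha^{1/2}\leq h/2 .
\]

As long as $|y|\leq h$, the flow of $f_1$ is
\[
\dot x_0=-\kappa\lambda x_0+O(\alpha),\qquad\dot x_1=\lambda x_1-\alpha\psi(x_0/\ell),\qquad\dot x_i=-\kappa\lambda x_i\quad(i\geq2).
\]
As $\alpha\leq c\ell$, the coordinate $x_0$ decreases from $2\ell$ to $\ell$ at a speed of order $\ell$, in a time $T$ of order one. During this time $|x_1|\leq C\alpha<h/2$, so the condition $|y|\leq h$ persists. At the end,
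\[
e^{-\lambda T}x_1(T)=x_1(0)-\alpha\int_0^Te^{-\lambda t}\psi(x_0(t)/\ell)\,dt\leq(Cc_2-c)\alpha<0 .
\]

The trajectory therefore leaves the cube through $x_1=\delta$ under $f_0$, and through $x_1=-\delta$ under $f_1$. In both cases its other coordinates are $O(\alpha^\kappa)$, and it stays above the levels of the perturbation from then on. Domains of attraction are open. So by Lemma \ref{lem:chain}(c), all of $S_\beta$ goes to one mode $p_+$ under $f_0$, and to a different mode under $f_1$.

A fixed small ball $B$ around $p_+$ goes to $p_+$ under both densities. Thus $S_\beta$ and $B$ lie in the same cluster of $\mathscr C_{f_0}$ and in different clusters of $\mathscr C_{f_1}$. Any matching of the clusters mislabels one of the two sets entirely, so the distance is at least $\min\{|S_\beta|,|B|\}\geq c\beta$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:minimax} and \ref{thm:holder}]
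For Theorem \ref{thm:holder}, take $h=\ell=\delta/4$ and $\alpha=\eps$ in Lemma \ref{lem:divert}.

For Theorem \ref{thm:minimax} we use Le Cam's two-point method \cite[Chapter 2]{Ts09}. The distance $\dm_{\rm Leb}$ satisfies the triangle inequality, as one sees by composing matchings, and $\dm_{f_i}\geq c\dm_{\rm Leb}$. Hence every $\hat{\mathscr C}$ satisfies
\begin{align*}
\sum_{i=0}^1\mathbb E_{f_i}\dm_{f_i}(\hat{\mathscr C},\mathscr C_{f_i})
&\geq c\,\dm_{\rm Leb}(\mathscr C_{f_0},\mathscr C_{f_1})\int\min\{f_0^{\otimes n},f_1^{\otimes n}\}\\
&\geq c\,(\alpha\ell^{1/\kappa})^{1/F_m}\exp(-Cn\alpha^2h^{d+1}\ell).
\end{align*}
The last step uses $\int\min\{f_0^{\otimes n},f_1^{\otimes n}\}\geq\frac12\exp\{-n\,{\rm KL}(f_1,f_0)\}$ and the bound of the Kullback--Leibler divergence by the $\chi^2$ divergence.

Take $h=(n\ell)^{-1/(2s+d-1)}$ and $\alpha=ch^{s-1}$, so that the exponential factor is bounded below. There are two choices of $\ell$.
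\begin{itemize}
\item If $\ell=\delta/4$, then $h\leq\ell$ for large $n$, and $\alpha\ell^{1/\kappa}\asymp n^{-(s-1)/(2s+d-1)}$.
\item If $\ell=n^{-1/(2s+d)}$, then $h=\ell$, and $\alpha\ell^{1/\kappa}\asymp n^{-(s-1+1/\kappa)/(2s+d)}$.
\end{itemize}
The larger of the two resulting bounds is $c\,n^{-\vartheta/F_m}$. The choice $h=\ell=\delta/4$ and $\alpha=n^{-1/2}$ gives the parametric bound stated in Remark 2.
\end{proof}

\end{document}
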